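# Inertial manifolds for the Navier–Stokes and Boussinesq equations on the sphere

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the two-dimensional Navier–Stokes equations on the sphere, rotating or not, have an inertial manifold for every viscosity and every time-independent square-integrable force. The manifold is a $C^{1,\alpha}$ graph over finitely many spherical harmonics, and it tracks every solution exponentially. The same holds for the Boussinesq equations at every Prandtl number, for Zoll metrics, and for convection on a hemisphere with a stress-free boundary. The main tool is a Carleman estimate for the heat operator with an arbitrarily large drift that is only measurable in time.

## 1. Introduction

### 1.1. The problem and previous results

An *inertial manifold* [4] is a finite-dimensional, positively invariant Lipschitz manifold that attracts all solutions exponentially. On it, the PDE reduces to a finite system of ODEs. As Cao, Jolly and Titi recall in [1], its existence has been open since the 1980s for the 2D Navier–Stokes equations, and hence for 2D convection. They construct a substitute, the *determining form*, which is an ODE in an infinite-dimensional space of trajectories.

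The obstacle is that advection loses one derivative. For such a nonlinearity, with Lipschitz constant $L$, the classical theory requires a gap
$$\nu\big(\sqrt{\lambda_{k+1}}-\sqrt{\lambda_k}\big)>L \tag{1.1}$$
between eigenvalues of the Laplacian [9, 20]. On the sphere the nonzero gaps in brackets tend to $1$, so (1.1) is a small Reynolds number condition. The best previous results known to us are the following.

- Inertial forms were announced on the torus by Kwak [12] and on the sphere by Temam and Wang [16]. Both arguments use the Kwak transform and contain an error, which is explained by Kostianko and Zelik [9].
- Vu and Nguyen [17] recently treated flows on spheres near a small periodic solution, assuming (1.1). They list the general problem as open.
- For arbitrary forces, Mañé projections reduce the dynamics on the attractor to finitely many variables, but with only Hölder regularity; see [20].
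- Inertial manifolds exist for hyperviscous and regularized Navier–Stokes equations [5, 7], by the spatial averaging method of [13].
- Changes of variables overcome (1.1) for classes of one-dimensional equations [8] and for a Smoluchowski equation on the sphere, whose drift is a gradient [18]. General scalar equations in one dimension are treated in [11].

We solve the problem on the sphere, for the unmodified equations and with no smallness assumption.

### 1.2. Results

A *Zoll metric* is one whose geodesics are all closed with the same minimal period, which we normalize to $2\pi$. Let $\Sigma$ be $S^2$ with the round metric or any other Zoll metric. Let $\Delta_H\ge0$ be the Hodge Laplacian on vector fields, and let $\perp$ denote rotation by $\pi/2$. Consider
$$\begin{aligned}
&\partial_tu+\nabla_uu+\nu\Delta_Hu+c\,u^\perp+\nabla\varpi=f+\theta\,\mathbf e,&&\operatorname{div}u=0,\\
&\partial_t\theta+u\cdot\nabla\theta-\kappa\Delta\theta=q,&&\textstyle\int_\Sigma\theta=0 .
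\end{aligned}\tag{1.2}$$
Here $\nu,\kappa>0$, the Coriolis parameter $c$ is a smooth function, and $\mathbf e$ is a smooth vector field. The sources $f,q\in L^2$ are time-independent, with $\int q=0$. The Navier–Stokes equations are obtained by deleting $\theta$.

Let $\mathcal H$ be the $L^2$ space of states $\mathbf u=(u,\theta)$ satisfying the two constraints, and put $\mathcal V=\mathcal H\cap(H^2\times H^1)$. The classical two-dimensional theory [3, 6] gives a solution semigroup $S(t)$ on $\mathcal H$. For $\gamma>0$, let $P$ be the spectral projector of $(\nu\Delta_H,-\kappa\Delta)$ in $\mathcal H$ onto the eigenvalues below $\gamma$, and put $Q=I-P$.

**Theorem 1.** *For any data as above, there are arbitrarily large $\gamma$ with the following property. There exist $\alpha>0$, a Lipschitz $C^{1,\alpha}$ map $\Phi:P\mathcal H\to Q\mathcal V$, and a bounded open set $\mathcal O\subset P\mathcal H$ such that*
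$$\mathcal M=\{p+\Phi(p):p\in\mathcal O\}$$
*satisfies:*

(a) *$S(t)\mathcal M\subset\mathcal M$ for $t\ge0$, and $\mathcal M$ contains the global attractor.*

(b) *For each bounded set $\mathcal B\subset\mathcal H$ there are $t_0,C$ such that every $\mathbf u_0\in\mathcal B$ admits $\mathbf u_1\in\mathcal M$ with*
$$\|S(t_0+t)\mathbf u_0-S(t)\mathbf u_1\|_{\mathcal V}\le Ce^{-\gamma t}\qquad(t\ge0).$$

*The same holds for the Navier–Stokes equations alone. For these, on the round sphere, one may take $\gamma=\nu(\ell+1)^2$ for every sufficiently large integer $\ell$. Then $P$ projects onto the harmonics of degree at most $\ell$, and $\dim\mathcal M=\ell(\ell+2)$.*

Thus the long-time Navier–Stokes dynamics are exactly those of the finite $C^{1,\alpha}$ system
$$\dot p=P\big(f-\nu\Delta_Hp-\nabla_uu-c\,u^\perp\big),\qquad u=p+\Phi(p).$$
Moreover, $\|u-u'\|_{H^2}\le C\|P(u-u')\|_{L^2}$ for any two points of the attractor. So finitely many modes at a single instant determine the state, with Lipschitz dependence. Section 5 also covers the deformation Laplacian and the hemispherical version of the Rayleigh–Bénard system of [1].

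In three dimensions we obtain the same reduction for solutions that remain bounded.

**Theorem 2.** *Consider the Navier–Stokes equations on the round $S^3$, with $\nu>0$ and $f\in L^2$, and let $R>0$. There are arbitrarily large $\gamma$ for which some Lipschitz $C^{1,\alpha}$ graph $\mathcal M\subset H^2$ over finitely many Stokes modes has the following property. For every global strong solution with $\limsup_{t\to\infty}\|u(t)\|_{H^2}\le R$, there is a Navier–Stokes solution $\tilde u(t)\in\mathcal M$, defined for large $t$, such that $\|u(t)-\tilde u(t)\|_{H^2}=O(e^{-\gamma t})$.*

We do not settle the flat torus or the flat strip of [1]. Our method needs gaps of fixed size in the spectrum of $\sqrt{-\Delta}$, which these domains lack. We also make no attempt to obtain a good bound on $\dim\mathcal M$.

### 1.3. The idea

On the sphere, $\sqrt{-\Delta}$ generates, to leading order, translation along closed geodesics. Near frequency $N$, the operator $\partial_t-\Delta-N^2+v\cdot\nabla$ therefore resembles a family of Cauchy–Riemann operators with potentials on the cylinders $\mathbb R\times\text{(geodesic)}$.

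As in the similarity principle of Carleman, Bers and Vekua, a bounded gauge factor removes the oscillating part of the potential, however large it is. The remaining average is purely imaginary, and so it is harmless. Our gauge solves an equation in space and time, so it needs no time regularity of $v$. This is what allows us to cut off the nonlinearity.

Averaging over closed geodesics is due to Weinstein [19] and Colin de Verdière [2]. Gauge transformations were used for one-dimensional attractors in [10, 8]. The construction of inertial manifolds in weighted $L^2$ spaces follows [14, 20], but we replace the contraction argument by a continuity method.

## 2. Frequency shifts of vector fields

In Sections 2–4, $\Sigma$ is a round sphere $S^d$, $d\ge2$, or any closed Zoll manifold. Let $A=-\Delta$ act on functions. We use a self-adjoint operator $\Lambda$, commuting with $A$, such that
$$\operatorname{spec}\Lambda\subset\{a,a+1,a+2,\dots\}\ \text{ for some }a>0,\qquad A-\Lambda^2\text{ is bounded}.\tag{2.1}$$
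On $S^d$ take $a=(d-1)/2$ and $\Lambda=(A+a^2)^{1/2}$. This equals $\ell+a$ on harmonics of degree $\ell$.

On a Zoll manifold, [2] provides a self-adjoint pseudodifferential operator of order $-1$, commuting with $A$, whose sum with $\sqrt A$ has spectrum in a translate of $\mathbb Z$. We take this sum as $\Lambda$, changed on finitely many eigenspaces to make it positive.

Let $\Pi_\lambda$ be the eigenprojections of $\Lambda$, with $\Pi_\lambda=0$ off the spectrum. Call an operator an *$m$-shift* if it maps the range of $\Pi_\lambda$ into that of $\Pi_{\lambda+m}$ for every $\lambda$. The norm of a shift is the supremum of its norms on the eigenspaces. The $m$-shift part of an operator $X$ is
$$X_m=\sum_\lambda\Pi_{\lambda+m}X\Pi_\lambda=\frac1{2\pi}\int_0^{2\pi}e^{-imr}\,e^{ir\Lambda}Xe^{-ir\Lambda}\,dr .\tag{2.2}$$
It satisfies $[\Lambda,X_m]=mX_m$. We identify a vector field $X$ with the operator $X\cdot\nabla$.

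**Lemma 3.** *There is a space $\mathcal X$ of smooth real vector fields, uniformly dense in the continuous ones, such that for $X,Y\in\mathcal X$:*

1. *$\|(X-\sum_{|m|\le K}X_m)\Lambda^{-1}\|\to0$ as $K\to\infty$;*
2. *$[X_m,Y_n]\Lambda^{-1}$ is bounded for all $m,n$;*
3. *$X_0+X_0^*$ is bounded.*

*Proof.* Part 3 follows from $X+X^*=-\operatorname{div}X$ and (2.2).

*Round spheres.* Let $\mathcal X$ consist of the combinations of the rotation fields $x_i\partial_j-x_j\partial_i$ with polynomial coefficients. It is dense by the Weierstrass theorem. Rotation fields preserve the degree of a harmonic, and multiplication by $x_i$ changes it by $\pm1$. Hence there is $K$ with $X_m=Y_m=0$ for $|m|>K$. This gives part 1.

Let $Z_j$ be the $j$-fold commutator $[A,[A,\dots[A,X]]]$, with $Z_0=X$. Both $Z_j$ and $[Z_j,Y]$ are differential operators of order at most $j+1$. Since $A=\Lambda^2-a^2$,
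$$Z_j\Pi_\lambda=\sum_m(2m\lambda+m^2)^jX_m\Pi_\lambda .$$
Also $X_m\Pi_\lambda$ and $Y_m\Pi_\lambda$ have norm $O(\lambda)$. So for each fixed integer $r$,
$$\Pi_{\lambda+r}[Z_j,Y]\Pi_\lambda=(2\lambda)^j\sum_{|m|\le K}m^j[X_m,Y_{r-m}]\Pi_\lambda+O(\lambda^{j+1}).$$
The left side is $O(\lambda^{j+1})$. Therefore
$$\sum_{|m|\le K}m^j[X_m,Y_{r-m}]\Pi_\lambda=O(\lambda),\qquad j=0,\dots,2K .$$
The Vandermonde matrix $(m^j)$ is invertible, so each $[X_m,Y_{r-m}]\Pi_\lambda$ is $O(\lambda)$. This is part 2.

*Zoll manifolds.* Let $\mathcal X$ consist of all smooth real fields. The operator $[\Lambda,[\Lambda,X]]$ has order one, and its $m$-shift part is $m^2X_m$. Hence $\|X_m\Lambda^{-1}\|=O(m^{-2})$, which gives part 1.

By Egorov's theorem [15], the operators $X(r)=e^{ir\Lambda}Xe^{-ir\Lambda}$, $0\le r\le2\pi$, form a bounded family of scalar pseudodifferential operators of order one. So do the commutators $[X(r),Y(r')]$. Integrating in $r,r'$ as in (2.2) gives part 2. ∎

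## 3. The Carleman estimate

Norms of functions in this section are those of complex $L^2(\mathbb R\times\Sigma)$.

**Theorem 4.** *Let $\mathcal K$ be a compact set of continuous real vector fields, in the uniform topology, and let $0<\delta\le\frac12$. There are $C_0,N_0$ such that*
$$N\|w\|+\|\nabla w\|\le C_0\big\|(\partial_t+A-N^2+v(t)\cdot\nabla)w\big\|$$
*for every real $N\ge N_0$ with $\operatorname{dist}(N,a+\mathbb Z)\ge\delta$, every measurable $v:\mathbb R\to\mathcal K$, and every $w\in H^1(\mathbb R;L^2)\cap L^2(\mathbb R;H^2)$.*

*Proof.* **Step 1: reduction to finitely many shifts.** Put
$$U=1+\sup_{v\in\mathcal K}\|(v\cdot\nabla)\Lambda^{-1}\|,\qquad C_*=3\delta^{-1}e^{2\pi U}.$$
By compactness and Lemma 3(1), there are an integer $K$ and finitely many operators $B^j=\sum_{|m|\le K}X^j_m$, with $X^j\in\mathcal X$, such that each $v\in\mathcal K$ satisfies
$$\|(v\cdot\nabla-B^j)\Lambda^{-1}\|\le\frac1{4C_*}\quad\text{for some }j .$$
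Let $B(t)$ be the first such $B^j$ for $v(t)$. It is measurable in $t$, and $\|B(t)\Lambda^{-1}\|\le U$. It suffices to prove, for large $N$, that
$$\|(\Lambda+N)w\|\le C_*\|(\partial_t+\Lambda^2-N^2+B(t))w\|.\tag{3.1}$$
Indeed, replacing $\Lambda^2+B$ by $A+v\cdot\nabla$ changes the right side by at most $\frac14\|\Lambda w\|+C\|w\|$. For large $N$ this is absorbed by the left side, which controls $N\|w\|+\|\nabla w\|$.

From now on, constants in $O(\cdot)$ may depend on $U$, $\delta$, $K$ and the finite family $\{B^j\}$. They do not depend on $N$, $w$, or the function $t\mapsto B(t)$.

**Step 2: rescaling.** Use the time $\tau=2Nt$, and set
$$D=\Lambda-N,\qquad\rho=\frac{\Lambda+N}{2N}=1+\frac D{2N},\qquad b(\tau)=B(\Lambda+N)^{-1}.$$
Then $|D|\ge\delta$, $\rho\ge\frac12$ and $\|b\|\le U$. Inequality (3.1) becomes
$$\|\rho w\|\le C_*\|h\|,\qquad\text{where }h=(\partial_\tau+D\rho+b\rho)w .$$
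Put $\Theta=\|h\|+\|\rho w\|$. Since $D\rho$ is self-adjoint and independent of $\tau$,
$$\|D\rho w\|\le\|(\partial_\tau+D\rho)w\|\le\|h\|+U\|\rho w\|.$$
Consequently
$$\|w\|+\|Dw\|=O(\Theta),\qquad\|\rho w-w\|=O(\Theta/N).\tag{3.2}$$

**Step 3: the shifts almost commute.** We have $b=\sum_{|m|\le K}b_m$, where $b_m=B_m(\Lambda+N)^{-1}$. Let $B,B'$ be the values of $B$ at times $\tau,\tau'$. For $N\ge2K$,
$$b_m(\tau)b_n(\tau')\Pi_\lambda=\frac{B_mB'_n\Pi_\lambda}{(\lambda+N+n)(\lambda+N)}=\frac{B_mB_n'\Pi_\lambda}{(\lambda+N)^2}+O\Big(\frac{\lambda^2}{(\lambda+N)^3}\Big).$$
Parts 2 and 3 of Lemma 3 now give, in operator norm and uniformly in $\tau,\tau'$,
$$[b_m(\tau),b_n(\tau')]=O(1/N),\qquad b_0+b_0^*=O(1/N).\tag{3.3}$$

**Step 4: the gauge.** Define
$$\Psi(\tau)=\int_0^\infty\sum_{m=1}^Ke^{-ms}\big(b_m(\tau-s)-b_{-m}(\tau+s)\big)\,ds .$$
Its $m$-shift part satisfies $\Psi_m'+m\Psi_m=b_m$ for $m\ne0$. Hence, for almost every $\tau$,
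$$\Psi'+[D,\Psi]=b-b_0 .\tag{3.4}$$

We need a bound on $\Psi$ that does not depend on the approximation made in Step 1. By (2.2), Cauchy–Schwarz and Parseval, any scalars $c_m$ satisfy
$$\Big\|\sum_mc_mb_m(\tau)\Big\|\le\frac U{2\pi}\int_0^{2\pi}\Big|\sum_mc_me^{-imr}\Big|\,dr\le U\Big(\sum_m|c_m|^2\Big)^{1/2}.$$
Therefore
$$\|\Psi(\tau)\|\le2U\int_0^\infty\frac{ds}{\sqrt{e^{2s}-1}}=\pi U .$$
Set $G=e^{\Psi}$, so that $\|G^{\pm1}\|\le e^{\pi U}$.

The operator $\Psi$ is a finite combination of bounded shifts, with bounded Lipschitz coefficients. Thus $G$ is Lipschitz in $\tau$. The function
$$r\mapsto e^{ir\Lambda}Ge^{-ir\Lambda}=\exp\Big(\sum_me^{imr}\Psi_m\Big)$$
is smooth in operator norm, and its first two derivatives are $O(1)$. So $G$ preserves the domain of $\Lambda^2$, and
$$[D,G]=O(1),\qquad[D,[D,G]]=O(1).\tag{3.5}$$

By (3.3), $[\Psi,b_n]=O(1/N)$. It follows that $[e^{r\Psi},b_n]=O(1/N)$ for $0\le r\le1$. Apply the derivation $\partial_\tau+[D,\cdot\,]$ to $e^\Psi$ and use (3.4):
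$$G'+[D,G]=\int_0^1e^{r\Psi}(b-b_0)e^{(1-r)\Psi}\,dr=Gb-b_0G+O(1/N).\tag{3.6}$$

**Step 5: conjugation.** Put $z=Gw$, which belongs to the same space as $w$. We have
$$D\rho=D+\frac{D^2}{2N},\qquad[D^2,G]=2[D,G]D+[D,[D,G]].$$
Using (3.2), (3.5) and (3.6), we obtain
$$\begin{aligned}
(\partial_\tau+D\rho+b_0)z&=G(h-b\rho w)+\big(G'+[D,G]+b_0G\big)w+\frac{[D^2,G]w}{2N}\\
&=Gh+Gb(w-\rho w)+O(\Theta/N)\\
&=Gh+O(\Theta/N).
\end{aligned}\tag{3.7}$$

Take the real part of the space-time inner product of (3.7) with $Jz$, where $J=\operatorname{sgn}D$. The time derivative contributes zero. The term $D\rho z$ contributes $(|D|\rho z,z)\ge\frac\delta2\|z\|^2$. Since $b_0$ commutes with $J$, it contributes
$$\tfrac12\big((b_0+b_0^*)z,Jz\big)=O(\|z\|^2/N).$$
As $\|z\|=O(\Theta)$, we conclude that
$$\tfrac\delta2\|z\|\le e^{\pi U}\|h\|+O(\Theta/N).$$
Finally, $\|w\|\le e^{\pi U}\|z\|$, so (3.2) gives
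$$\|\rho w\|\le2\delta^{-1}e^{2\pi U}\|h\|+\frac CN\big(\|h\|+\|\rho w\|\big).$$
For large $N$ this implies (3.1). ∎

## 4. An inertial manifold theorem for advective systems

### 4.1. Statement

Let $\mathcal L=\operatorname{diag}(\nu_1A,\dots,\nu_nA)$ with all $\nu_i>0$. Let $H$ be a closed subspace of $L^2(\Sigma;\mathbb R^n)$ that reduces both $A$ and $\mathcal L$. Write $\|y\|_s=\|(1+A)^{s/2}y\|$, $H_s=H\cap H^s$ and $V=H_1$. Consider
$$\partial_ty+\mathcal Ly+\mathcal N(y)=f_0,\qquad\mathcal N(y)=v(y)\cdot\nabla y+Ty+g(y),\qquad f_0\in V',\tag{4.1}$$
where $v(y)\cdot\nabla$ acts on each component. We assume that $\mathcal N(V)\subset H$ and that:

- $v$ is a compact linear map from $H_{3/4}$ to the continuous real vector fields;
- $T$ is strictly triangular: $(Ty)_i=\sum_{j>i}a_{ij}\cdot\nabla y_j$, with bounded vector fields $a_{ij}$;
- $g:H_{3/4}\to L^2$ is a continuous polynomial of degree at most two.

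Call $\gamma>0$ *nonresonant* if
$$\operatorname{dist}\big(\sqrt{\gamma/\nu_i},\,a+\mathbb Z\big)>\frac1{4n}\quad\text{for all }i .$$
This is an open condition. Each $i$ excludes a set of values of $\sqrt\gamma$ of density $1/(2n)$, so there are arbitrarily large nonresonant $\gamma$. By (2.1), large nonresonant numbers are not eigenvalues of $\mathcal L$. Let $P$ be the spectral projector of $\mathcal L$ in $H$ below $\gamma$, and put $Q=I-P$.

**Theorem 5.** *For each $R\ge1$ there is a smooth map $F:V\to H$, with $F$, $DF$, $D^2F$ bounded and $F=\mathcal N$ on $\{\|y\|_1\le R\}$, with the following property. Let $\tilde S(t)$ be the semiflow on $V$ of*
$$\partial_ty+\mathcal Ly+F(y)=f_0.\tag{4.2}$$
*For every sufficiently large nonresonant $\gamma$ there are $\alpha>0$ and a Lipschitz $C^{1,\alpha}$ map $\Phi:PH\to QV$ whose graph $\tilde{\mathcal M}$ satisfies:*

1. *$\tilde S(t)\tilde{\mathcal M}=\tilde{\mathcal M}$, and $\tilde{\mathcal M}$ contains every complete trajectory that is bounded in $V$.*
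2. *For each $y_0\in V$ there is $y_1\in\tilde{\mathcal M}$ with*
$$\|\tilde S(t)y_0-\tilde S(t)y_1\|_1\le C(1+\|y_0\|_1)e^{-\gamma t}\qquad(t\ge0).$$

Solutions are understood as mild solutions, continuous in $V$. They exist globally and are unique because $F:V\to H$ is globally Lipschitz. The proof occupies the rest of this section.

### 4.2. The linear estimate for systems

Let $\mathcal K$ be the closure of $\{v(y):\|y\|_{3/4}\le2R\}$. It is compact and convex, and it contains $0$. Put
$$W=H^1(\mathbb R;H)\cap L^2(\mathbb R;H_2)\subset C_b(\mathbb R;V).$$
There is a constant $C_1$ such that, for all large nonresonant $\gamma$,
$$\|w\|_{L^2(V)}+\sqrt\gamma\,\|w\|_{L^2(H)}\le C_1\big\|(\partial_t+\mathcal L-\gamma+\beta(t)\cdot\nabla+\sigma(t)T)w\big\|_{L^2}\tag{4.3}$$
for all $w\in W$ and all measurable $\beta:\mathbb R\to\mathcal K$ and $\sigma:\mathbb R\to[0,1]$.

To see this, let $h$ be the function inside the norm on the right. Apply Theorem 4 to $w_i$, with time rescaled by $\nu_i$, drift $\beta/\nu_i$ and $N=\sqrt{\gamma/\nu_i}$. This gives
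$$\|w_i\|_{L^2(H^1)}+\sqrt\gamma\,\|w_i\|_{L^2}\le C\Big(\|h_i\|_{L^2}+\sum_{j>i}\|w_j\|_{L^2(H^1)}\Big).$$
Use these inequalities in the order $i=n,n-1,\dots,1$.

### 4.3. The cut-off

Choose smooth functions $\psi,\chi$ with values in $[0,1]$ such that

- $\psi=1$ on $[0,R]$ and $\psi=0$ on $[2R,\infty)$;
- $\chi=1$ on $(-\infty,0]$, $\chi=0$ on $[2,\infty)$, and $|\chi'|\le1$.

For $\varepsilon>0$ set
$$F(y)=\sigma(y)\mathcal N(y),\qquad\sigma(y)=\psi(\|y\|_{3/4})\,\chi\Big(\varepsilon\log\frac{\|y\|_1}R\Big),$$
with $\sigma(0)=1$. Then $F=\mathcal N$ for $\|y\|_1\le R$. The map $F:V\to H$ is smooth, has bounded support, and is bounded together with its first two derivatives. Write
$$DF(y)w=\sigma(y)v(y)\cdot\nabla w+\sigma(y)Tw+E(y)w,\tag{4.4}$$
where
$$E(y)w=\sigma(y)\big(v(w)\cdot\nabla y+Dg(y)w\big)+\big(D\sigma(y)w\big)\mathcal N(y).$$
Note that $\sigma(y)v(y)\in\mathcal K$ for every $y$, whatever $\varepsilon$ is.

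If $\|y\|_{3/4}\le2R$, then $\|\mathcal N(y)\|\le C_R(1+\|y\|_1)$. The term of $E$ containing $\chi'$ vanishes unless $\|y\|_1\ge1$. Its norm is therefore at most
$$\varepsilon\frac{\|w\|_1}{\|y\|_1}\,C_R(1+\|y\|_1)\le2C_R\varepsilon\|w\|_1 .$$
All other terms of $E$ are bounded by $C(R,\varepsilon)\|w\|_{3/4}$. Interpolation gives
$$\|E(y)w\|\le3C_R\varepsilon\|w\|_1+C_\varepsilon\|w\| .$$
The constants $C_1$ and $C_R$ do not depend on $\varepsilon$. Fix $\varepsilon=1/(6C_RC_1)$. For all sufficiently large $\gamma$ we then have
$$C_1\|E(y)w\|\le\tfrac12\big(\|w\|_1+\sqrt\gamma\,\|w\|\big)\qquad(y,w\in V).\tag{4.5}$$

From now on, $\gamma$ is nonresonant and large enough for (4.3) and (4.5), and constants may depend on $\gamma$.

Translating the unknown by $y_*=\mathcal L^{-1}Qf_0\in QV$ removes $f_0$ from (4.2) and replaces $F$ by $F(y_*+\cdot)-Pf_0$. Below we use only the bounds on $F$, $DF$, $D^2F$ and the decomposition (4.4)–(4.5). These survive the translation, so we assume $f_0=0$.

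### 4.4. Solvability in weighted spaces

Let $Z_\gamma$ be the space of continuous $z:(-\infty,0]\to V$ with finite norm
$$|z|_\gamma=\sup_{t\le0}e^{\gamma t}\|z(t)\|_1+\|e^{\gamma t}z\|_{L^2(-\infty,0;V)} .$$

**Lemma 6.** *Let $y:\mathbb R\to V$ and $s:\mathbb R\to[0,1]$ be measurable. Let $\Gamma(t,z)$ be either*
$$s(t)\big(F(y(t)+z)-F(y(t))\big)\qquad\text{or}\qquad s(t)DF(y(t))z,$$
*and consider*
$$\partial_tz+\mathcal Lz+\Gamma(t,z)=h.\tag{4.6}$$

(a) *If $e^{\gamma t}h\in L^2(\mathbb R;H)$, there is exactly one solution with $e^{\gamma t}z\in W$. It satisfies $\|e^{\gamma t}z\|_W\le C\|e^{\gamma t}h\|_{L^2}$.*

(b) *If $e^{\gamma t}h\in L^2(-\infty,0;H)$ and $p\in PH$, there is exactly one solution $z\in Z_\gamma$ with $Pz(0)=p$. It satisfies $|z|_\gamma\le C(\|p\|+\|e^{\gamma t}h\|_{L^2})$.*

*The constant $C$ does not depend on $y$ or $s$.*

*Proof.* (a) For $r\in[0,1]$ define $\mathcal T_r:W\to L^2(\mathbb R;H)$ by
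$$\mathcal T_rw=(\partial_t+\mathcal L-\gamma)w+r\,\mathcal G(w),\qquad\mathcal G(w)=e^{\gamma t}\Gamma(t,e^{-\gamma t}w).$$
The map $\mathcal G:L^2(V)\to L^2(H)$ vanishes at $0$ and has Lipschitz constant at most $L_F=\sup\|DF\|$. The Fourier transform in $t$ shows that $\mathcal T_0$ is an isomorphism.

For $w,w'\in W$,
$$\mathcal T_rw-\mathcal T_rw'=(\mathcal T_0+M(t))(w-w'),$$
where $M(t)$ is $rs(t)$ times an average of operators $DF(\cdot)$. By (4.4) and convexity,
$$M(t)=\beta(t)\cdot\nabla+\sigma(t)T+E(t),$$
with measurable $\beta(t)\in\mathcal K$ and $\sigma(t)\in[0,1]$, and with $E(t)$ satisfying (4.5). So (4.3) gives
$$\|w-w'\|_{L^2(V)}\le2C_1\|\mathcal T_rw-\mathcal T_rw'\|_{L^2}.$$
Since $\|M(t)\|_{V\to H}\le L_F$ and $\mathcal T_0$ is an isomorphism, it follows that
$$\|w-w'\|_W\le C_2\|\mathcal T_rw-\mathcal T_rw'\|_{L^2},\tag{4.7}$$
with $C_2$ independent of $r$, $y$ and $s$.

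Suppose that $\mathcal T_r$ is bijective and $|r'-r|C_2L_F<1$. The equation $\mathcal T_{r'}w=k$ is equivalent to
$$w=\mathcal T_r^{-1}\big(k-(r'-r)\mathcal G(w)\big),$$
and the right side is a contraction on $W$. So $\mathcal T_{r'}$ is bijective. After finitely many steps, $\mathcal T_1$ is bijective. The bound follows from (4.7) with $w'=0$.

(b) The function $z^0=e^{-t\mathcal L}p$ satisfies $|z^0|_\gamma\le C\|p\|$. Subtracting it from $z$ replaces $h$ by $h-\Gamma(t,z^0)$ and, in the nonlinear case, $y$ by $y+z^0$. So we may assume $p=0$.

Set $s=0$ and $h=0$ for $t>0$. A solution of $\partial_tz+\mathcal Lz=0$ on $[0,\infty)$ with $z(0)\in V$ has $e^{\gamma t}z\in L^2(0,\infty;V)$ exactly when $Pz(0)=0$. Hence the solution from (a) restricts to a solution of our problem.

Conversely, any solution in $Z_\gamma$ with $Pz(0)=0$ extends to a solution on $\mathbb R$ with $w=e^{\gamma t}z\in L^2(\mathbb R;V)$. Then $(\partial_t+\mathcal L-\gamma)w\in L^2(\mathbb R;H)$, so $w\in W$. Uniqueness now follows from (a). ∎

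### 4.5. Proof of Theorem 5

**The graph.** Apply Lemma 6(b) with the nonlinear $\Gamma$, $s=1$, $y=0$ and $h=-F(0)$. For each $p\in PH$ we obtain exactly one solution $z_p\in Z_\gamma$ of (4.2) with $Pz_p(0)=p$. Define $\Phi(p)=Qz_p(0)$.

The graph $\tilde{\mathcal M}$ is then the set of values $z(0)$ of all solutions $z\in Z_\gamma$. A time translate of such a solution, continued forward if necessary, again lies in $Z_\gamma$. Every solution bounded in $V$ for $t\le0$ also lies in $Z_\gamma$. This proves part 1.

**Lipschitz continuity.** The difference $d=z_{p+k}-z_p$ solves (4.6) with $y=z_p$, $h=0$ and $Pd(0)=k$. Thus $|d|_\gamma\le C\|k\|$, and $\Phi$ is Lipschitz.

**Differentiability.** Choose $\alpha\in(0,1)$ so small that $\gamma'=(1+\alpha)\gamma$ is nonresonant and defines the same projector $P$. Let $\xi\in Z_\gamma$ solve
$$\partial_t\xi+\mathcal L\xi+DF(z_p)\xi=0,\qquad P\xi(0)=k .$$
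It depends linearly on $k$.

The function $d-\xi$ lies in $Z_\gamma\subset Z_{\gamma'}$ and satisfies $P(d-\xi)(0)=0$. It solves the same linear equation with right side
$$h=F(z_p)+DF(z_p)d-F(z_p+d).$$
Since $DF$ and $D^2F$ are bounded, $\|h\|\le C\|d\|_1^{1+\alpha}$. Hence $\|e^{\gamma't}h\|_{L^2}\le C|d|_\gamma^{1+\alpha}$. Lemma 6(b), with weight $\gamma'$, gives
$$\|\Phi(p+k)-\Phi(p)-Q\xi(0)\|_1\le C\|k\|^{1+\alpha}.$$
This Taylor estimate is uniform in $p$ and $k$, so $\Phi\in C^{1,\alpha}$.

**Tracking.** Let $z(t)=\tilde S(t)y_0$. Choose a smooth $\zeta$ with $\zeta=0$ for $t\le0$ and $\zeta=1$ for $t\ge1$, and regard $\zeta z$ as defined on $\mathbb R$. The function $\tilde z=\zeta z+d$ solves (4.2) on $\mathbb R$ exactly when
$$\partial_td+\mathcal Ld+F(\zeta z+d)-F(\zeta z)=\zeta F(z)-F(\zeta z)-\zeta'z .$$
The right side equals $-F(0)$ for $t<0$ and vanishes for $t>1$. On $[0,1]$ its norm is at most $C(1+\|y_0\|_1)$. Lemma 6(a) gives a solution with
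$$\|e^{\gamma t}d\|_W\le C(1+\|y_0\|_1).$$
For $t\le0$ we have $\tilde z=d\in Z_\gamma$, so $y_1=\tilde z(0)\in\tilde{\mathcal M}$. For $t\ge0$ we have $\tilde z-z=d-(1-\zeta)z$. The embedding $W\subset C_b(\mathbb R;V)$ now gives part 2. ∎

## 5. The fluid equations

### 5.1. Proof of Theorem 1

**Vorticity form.** There are no nonzero harmonic vector fields on $\Sigma$. So $u\mapsto\omega=\operatorname{curl}u$ is an isomorphism from the divergence-free $H^{s+1}$ fields onto the mean-zero $H^s$ functions, and it intertwines $\Delta_H$ and $A$. System (1.2) is equivalent to
$$\begin{aligned}
\partial_t\omega+\nu A\omega+u\cdot\nabla\omega+\mathbf e^\perp\!\cdot\nabla\theta+u\cdot\nabla c-\theta\operatorname{curl}\mathbf e&=\operatorname{curl}f,\\
\partial_t\theta+\kappa A\theta+u\cdot\nabla\theta&=q .
\end{aligned}$$
This is (4.1) for $y=(\omega,\theta)$, with $H$ the space of mean-zero pairs and
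$$v(y)=u,\qquad Ty=(\mathbf e^\perp\!\cdot\nabla\theta,\,0),\qquad g(y)=(u\cdot\nabla c-\theta\operatorname{curl}\mathbf e,\,0).$$
Both components of $\mathcal N(y)$ are divergences, so $\mathcal N(V)\subset H$. The map $v$ sends $H_{3/4}$ boundedly into $H^{7/4}$, which embeds compactly in $C^0$. Thus Theorem 5 applies. The space $V$ corresponds to $\mathcal V$, and the two definitions of $P$ agree. For the Navier–Stokes equations alone, take $n=1$ and $y=\omega$.

**An absorbing ball in $V$.** The usual energy estimates give
$$\begin{aligned}
\tfrac d{dt}\|\theta\|^2+\kappa\|\nabla\theta\|^2&\le C,\\
\tfrac d{dt}\|u\|^2+\nu\|\omega\|^2&\le C(1+\|\theta\|^2),\\
\tfrac d{dt}\|\omega\|^2+\nu\|\nabla\omega\|^2&\le C(1+\|\theta\|^2+\|u\|^2).
\end{aligned}$$
For data in a bounded subset of $\mathcal H$, the first two inequalities bound $\|\omega\|$ at some time in $(0,1)$. The Poincaré and Gronwall inequalities then give an absorbing ball for $y$ in $L^2$.

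We improve this twice, using Duhamel's formula on $[t-1,t]$ and the bound
$$\|e^{-t\mathcal L}\|_{H^s\to H^{s+r}}\le Ct^{-r/2}\qquad(0<t\le1,\ 0\le r<2).$$
The constant force $f_0\in V'$ contributes $\mathcal L^{-1}(1-e^{-\mathcal L})f_0\in V$.

- If $y$ is bounded in $L^2$, then $u$ is bounded in $H^1\subset L^8$. So $u\otimes y$ is bounded in $L^{8/5}\subset H^{-1/4}$, and $\mathcal N(y)$ is bounded in $H^{-5/4}$. One time unit later, $y$ is bounded in $H^{1/2}$.
- Then $u$ is bounded in $H^{3/2}$, whose elements are multipliers on $H^{1/2}$. So $\mathcal N(y)$ is bounded in $H^{-1/2}$. One time unit later, $y$ is bounded and continuous in $H^1$.

Hence there is $R\ge1$ such that the trajectories from any bounded subset of $\mathcal H$ enter $\{\|y\|_1\le R/2\}$ by a common time and stay there. This ball is compact in $\mathcal H$. So the global attractor exists and consists of complete trajectories in this ball.

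**Removing the cut-off.** Apply Theorem 5 with this $R$, and let $\mathcal D=\{\|y\|_1<R\}$. Choose $t_*$ such that $S(t)\mathcal D\subset\mathcal D$ for $t\ge t_*$. Define
$$\mathcal M=\{y\in\tilde{\mathcal M}:\ \tilde S(t)y\in\mathcal D\text{ for }0\le t\le t_*\}.$$
This set is bounded and relatively open in $\tilde{\mathcal M}$. It is therefore the graph of $\Phi$ over a bounded open set $\mathcal O$.

Equations (4.1) and (4.2) agree in $\mathcal D$. If $y\in\mathcal M$, then $S(t)y$ lies in $\mathcal D$ for all $t\ge0$, by the choice of $t_*$, and so it equals $\tilde S(t)y$ for all $t\ge0$. Thus $\mathcal M$ consists exactly of the points of $\tilde{\mathcal M}$ whose whole forward orbit lies in $\mathcal D$. Together with Theorem 5(1), this proves (a).

For (b), wait until the trajectories from $\mathcal B$ stay in the ball of radius $R/2$, and apply Theorem 5(2). After a further fixed time, the tracking error stays below $R/2$. From then on the tracking solution remains in $\mathcal D$. It therefore lies in $\mathcal M$ and solves (1.2).

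Finally, on the round $S^2$ we have $a=\frac12$. For $n=1$, every $\gamma=\nu(\ell+1)^2$ is nonresonant and lies between $\nu\ell(\ell+1)$ and $\nu(\ell+1)(\ell+2)$. ∎

### 5.2. Two variants

**Convection on a hemisphere.** Consider (1.2) on the round hemisphere $\{x_3>0\}$, with $c=2\Omega x_3$ and $\mathbf e=g_0\nabla x_3$ for constants $\Omega,g_0$. Drop the mean-zero conditions, and impose the stress-free, fixed-temperature conditions
$$u\cdot\mathbf n=0,\qquad\operatorname{curl}u=0,\qquad\theta=0\quad\text{on the equator}.$$
Reflection identifies this problem with (1.2) on $S^2$, with $\omega$, $\theta$, $\operatorname{curl}f$ and $q$ odd in $x_3$. The space $H$ of odd pairs reduces $A$ and $\mathcal L$, and $\mathcal N$ preserves oddness. The proof above applies in this space, so **Theorem 1 holds on the hemisphere.**

In particular, take $\Omega=0$, $f=0$ and $q=-2\kappa x_3/l$ with $l>0$. Then $\vartheta=\theta+x_3/l$ satisfies, after a change of pressure,
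$$\partial_tu+\nabla_uu+\nu\Delta_Hu+\nabla\varpi=g_0\vartheta\,\nabla x_3,\qquad\partial_t\vartheta+u\cdot\nabla\vartheta-\kappa\Delta\vartheta=\frac{u\cdot\nabla x_3}l .$$
This is the Rayleigh–Bénard system of [1], with the vertical unit vector replaced by the gradient of the height on the hemisphere. It has an inertial manifold at all Rayleigh and Prandtl numbers.

**The deformation Laplacian.** On the round sphere, the Navier–Stokes viscous term is often taken to be $\nu(\Delta_H-2)u$. Let $c=2\Omega x_3$, and let $u$ and $f$ be orthogonal to the rigid rotations, which this viscosity does not damp.

Let $H$ be spanned by the harmonics of degree at least $2$, and add $-2\nu\omega$ to $g$. Up to sign, $u\cdot\nabla x_i$ is a rotation field applied to $A^{-1}\omega$. So it lies in $H$ and is orthogonal to $\omega$. This gives $\mathcal N(V)\subset H$. Since $A-2\ge\frac23A$ on $H$, the energy estimates persist. So Theorem 1 holds for this model too, with the three rotation modes removed.

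### 5.3. Proof of Theorem 2

Regard tangent fields on $S^3$ as maps into $\mathbb R^4$. For a divergence-free tangent field $w$, the Gauss formula gives $Aw=\nabla^*\nabla w+w$, where $A$ acts on Cartesian components. Since $\Delta_H=\nabla^*\nabla+2$, we have $\Delta_Hw=(A+1)w$.

Let $H\subset L^2(S^3;\mathbb R^4)$ be the space of divergence-free tangent fields. It has an orthonormal basis of smooth eigenfields of $\Delta_H$, so it reduces $A$. The curl commutes with $\Delta_H$ and is an isomorphism $H_{s+1}\to H_s$. The vorticity $\omega=\operatorname{curl}u$ satisfies
$$\partial_t\omega+\nu A\omega+u\cdot\nabla\omega-\omega\cdot\nabla u+\nu\omega=\operatorname{curl}f,$$
where derivatives act on Cartesian components.

This is (4.1) with $v(\omega)=u$, $T=0$ and $g(\omega)=\nu\omega-\omega\cdot\nabla u$. We check the hypotheses:

- The Lie bracket $u\cdot\nabla\omega-\omega\cdot\nabla u$ is tangent and divergence-free, so $\mathcal N(V)\subset H$.
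- The embedding $H^{7/4}\subset C^0$ is compact in dimension three, so $v$ is compact.
- Since $H^{3/4}\subset L^4$, we have $\|\omega\cdot\nabla u\|\le\|\omega\|_{L^4}\|\nabla u\|_{L^4}\le C\|\omega\|_{3/4}^2$.

Choose $R'\ge1$ such that $\|u\|_{H^2}\le R+1$ implies $\|\omega\|_1\le R'/2$. Apply Theorem 5 with radius $R'$, and let $\mathcal M=\operatorname{curl}^{-1}\tilde{\mathcal M}$. A solution as in Theorem 2 eventually stays in the ball of radius $R'/2$, where it solves (4.2). Its tracking solution eventually stays in the ball of radius $R'$, and so solves the Navier–Stokes equations from then on. ∎
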